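\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\bf C}}
\def\G{{\cal G}}
\def\Res{\mathop{\rm Res}\nolimits}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\title{Gaps in inverse series and limits of plane polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how closely a composition of polynomials of given degrees can
approximate the identity. This proves Furter's Rigidity Conjecture, for any
number of factors, and the Polydegree Conjecture for polynomial automorphisms
of the plane. We also describe all degenerations of automorphisms in which the
length drops by at most one, and find the irreducible components of the variety
of automorphisms of degree at most $n$. A related result on constant terms of
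powers of Laurent polynomials is included.
\end{abstract}

\section{Introduction and results}

The following theorem was proved by Furter \cite{F15} in his work on
automorphisms of the plane.

\begin{known}
Let $p$ and $q$ be complex polynomials of the form $z+O(z^2)$, of degrees at most
$m+1$ and $n+1$, where $\min\{m,n\}\le2$. If $q(p(z))=z+O(z^{m+n+2})$ as $z\to0$,
then $p(z)=q(z)=z$.
\end{known}

The hypothesis imposes $m+n$ equations on $m+n$ coefficients, although $q\circ p$
may have degree $(m+1)(n+1)$. Furter's Rigidity Conjecture $R(m,n)$ asserts that
the restriction on $\min\{m,n\}$ is unnecessary. Edo and van den Essen \cite{EE}
showed that it would follow from their Strong Factorial Conjecture.

The conjecture comes from the group $\G$ of polynomial automorphisms of $\C^2$.
Call an automorphism \emph{triangular} if it has the form
$(x,y)\mapsto(ax+b,cy+p(x))$. By Jung's theorem every $f\in\G$ can be written as
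\begin{equation}\label{jung}
f=\alpha_l\circ\tau_l\circ\alpha_{l-1}\circ\dots\circ\tau_1\circ\alpha_0 ,
\end{equation}
where the $\alpha_i$ are affine, $\tau_i$ is triangular of degree $d_i\ge2$, and
$\alpha_1,\dots,\alpha_{l-1}$ are not triangular. The \emph{polydegree}
$d=(d_1,\dots,d_l)$ and the \emph{length} $\ell(d)=l$ depend only on $f$, and both
$f$ and $f^{-1}$ have degree $|d|:=d_1\cdots d_l$; see \cite[\S2]{FM}. Affine maps
have empty polydegree.

The automorphisms of degree at most $n$ form an algebraic variety $\G_{\le n}$
\cite{BCW}. Those of polydegree $d$ form an irreducible constructible subset
$\G_d$, whose closure $\overline{\G_d}$ is therefore the same in the Zariski and
Euclidean topologies. We write $e\preceq d$ if $e$ is obtained from $d$ by
finitely many steps of the following two kinds:
\begin{itemize}
\item lower an entry by $1$, deleting it if it becomes $1$;
\item replace two adjacent entries $a,b$ by the single entry $a+b-1$.
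\end{itemize}
This order is due to Furter, and so is the next result \cite{F15}.

\begin{known}
If $R(m,n)$ holds and $d=(m+1,n+1)$, then $\overline{\G_d}$ is the union of the
$\G_e$ with $e\preceq d$.
\end{known}

The inclusion $\G_{(a+b-1)}\subset\overline{\G_{(a,b)}}$ is known as the
Polydegree Conjecture. Besides the cases given by Theorems A and B, it was proved
by Edo \cite{Edo} when one of $a-1$, $b-1$ divides the other, and further cases
were verified by computer by Lewis, Perry and Straub \cite{LPS}. We know of no
earlier proof of either conjecture in general.

We prove both conjectures in stronger forms. Fix positive integers
$m_1,\dots,m_k$, put $M=m_1+\dots+m_k$, and write
\begin{equation}\label{comp}
p_j(z)=z+\sum_{i=1}^{m_j}a_{j,i}z^{i+1},\qquad
F(z)=(p_k\circ\dots\circ p_1)(z)=z+\sum_{i\ge1}c_iz^{i+1}.
\end{equation}

\begin{thm}\label{rigid}
If $c_1=\dots=c_M=0$, then $p_j(z)=z$ for all $j$.
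\end{thm}

The case $k=2$ is the Rigidity Conjecture. It can be restated in terms of
inverse functions.

\begin{cor}\label{gap}
Let $p(z)=z+O(z^2)$ be a polynomial of degree $m+1\ge2$, with local inverse
$z+\sum_{i\ge1}g_iz^{i+1}$. Then no $m$ consecutive coefficients $g_i$ vanish.
\end{cor}

The number $M$ in Theorem \ref{rigid} cannot be lowered. In fact the extremal
compositions can be counted exactly.

\begin{thm}\label{count}
For every $(\gamma_1,\dots,\gamma_M)\in\C^M$ the system $c_i=\gamma_i$,
$1\le i\le M$, in the unknowns $a_{j,i}$ has exactly
$$\frac{M!}{m_1!\cdots m_k!}$$
solutions, counted with multiplicity. If
$\gamma_1=\dots=\gamma_{M-1}=0$ and $\gamma_M\ne0$, then all solutions are simple.
\end{thm}

For automorphisms we obtain a result which applies to every length.

\begin{thm}\label{closure}
Let $d$ and $e$ be polydegrees.

{\rm(i)} If $e\preceq d$, then $\G_e\subset\overline{\G_d}$.

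{\rm(ii)} If $\G_e$ meets $\overline{\G_d}$ and $\ell(e)\ge\ell(d)-1$, then
$e\preceq d$.
\end{thm}

Part (i) contains the Polydegree Conjecture. The case of equal lengths in (ii) is
due to Furter \cite{F15}. An example of Edo and Furter, recalled in \S6, shows
that $\ell(d)-1$ cannot be replaced by $\ell(d)-2$. We do not determine
$\overline{\G_d}$ completely when $\ell(d)\ge3$, but for length two Theorem
\ref{closure} gives the full answer.

\begin{cor}\label{two}
For all $a,b\ge2$ the set $\overline{\G_{(a,b)}}$ consists of the affine
automorphisms, the $\G_{(c)}$ with $c\le a+b-1$, and the $\G_{(a',b')}$ with
$a'\le a$ and $b'\le b$.
\end{cor}

The irreducible components of $\G_{\le n}$ were found by Furter \cite{F97} for
$n\le9$ and by Edo and Furter \cite{EF} for $n\le27$. The elementary part of our
proof of Theorem \ref{closure} gives them for all $n$.

\begin{thm}\label{components}
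For $n\ge2$ the irreducible components of $\G_{\le n}$ are the sets
$\overline{\G_e}$, where $e$ runs through the non-empty polydegrees with
$$|e|\le n<|e|\left(1+\frac1{\max_i e_i}\right).$$
Different $e$ give different components.
\end{thm}

Our last result concerns another problem on vanishing coefficients. Let
$L(z)=\sum_{j=-m}^{n}b_jz^j$, where $m,n\ge1$ and $b_{-m}b_n\ne0$. Duistermaat and
van der Kallen \cite{DK} showed that some power $L^\nu$ with $\nu\ge1$ has a
non-zero constant term. It is conjectured that one can take $\nu\le m+n$; see
\cite{ESV}, where this problem of Sturmfels is studied. We prove the following
case.

\begin{thm}\label{laurent}
If $\min\{m,n\}\le2$, then $L^\nu$ has a non-zero constant term for some $\nu$
with $1\le\nu\le m+n$.
\end{thm}

The method comes from Bergweiler, Eremenko and Langley \cite{BEL}. They realize
the zeros of a differential polynomial as critical points of an auxiliary map
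with a multiple fixed point, and produce many such zeros from the fact that every
Leau domain contains a singular value. We use this fact in the opposite
direction, to bound the multiplicity of a fixed point of a map with few critical
values.

\section{A lemma from complex dynamics}

We write $F^{\circ s}$ for the $s$-th iterate of $F$. The following classical
result of Leau and Fatou is proved in \cite[\S10]{Mil}.

\begin{lem}\label{fatou}
Let $F$ be a rational function of degree at least $2$ with
$F(z)=z+cz^{\nu+1}+O(z^{\nu+2})$ as $z\to0$, where $c\ne0$ and $\nu\ge1$. For each
of the $\nu$ numbers $v$ with $|v|=1$ and $cv^\nu<0$ there is a domain $U_v$ with
$F(U_v)\subset U_v$ and $0\notin U_v$ such that
$$F^{\circ s}(z)\to0\quad\text{and}\quad
\frac{F^{\circ s}(z)}{|F^{\circ s}(z)|}\to v\qquad(s\to\infty)$$
for all $z\in U_v$. Each $U_v$ contains a critical point of $F$.
\end{lem}

These are the Leau domains. They are pairwise disjoint and, being invariant,
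each of them contains a critical \emph{value}. This distinction is what we need:
under composition the degrees multiply, but the numbers of critical values at
most add.

\medskip
{\em Proof of Theorem \ref{rigid}.}
Suppose that some $p_j$ is not the identity. Then $\deg F\ge2$. Let $\nu$ be the
first index with $c_\nu\ne0$. By the chain rule, every finite critical value of
$F$ has the form
$$(p_k\circ\dots\circ p_j)(\zeta),\qquad p_j'(\zeta)=0,\quad 1\le j\le k.$$
The fixed point $\infty$ lies in no Leau domain at $0$. Hence Lemma \ref{fatou}
gives
\begin{equation}\label{nu}
\nu\le\sum_{j=1}^k(\deg p_j-1)\le M,
\end{equation}
contrary to the hypothesis.\hfill$\Box$

\medskip
{\em Proof of Corollary \ref{gap}.}
Suppose that $g_{n+1}=\dots=g_{n+m}=0$, where $n\ge0$, and put
$q(z)=z+\sum_{i=1}^ng_iz^{i+1}$. Then $q(p(z))=z+O(z^{m+n+2})$. Theorem
\ref{rigid}, with $k=1$ if $n=0$, gives $p(z)=z$, a contradiction.\hfill$\Box$

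\medskip
Replacing each $p_j(z)$ by $p_j(tz)/t$ has the effect
\begin{equation}\label{scale}
a_{j,i}\mapsto t^ia_{j,i},\qquad c_i\mapsto t^ic_i .
\end{equation}
This homogeneity turns Theorem \ref{rigid} into an estimate.

\begin{lem}\label{estimate}
There is a constant $C$, depending only on $m_1,\dots,m_k$, with the following
property. If $0<\varepsilon\le1$ and $|c_i|\le\varepsilon$ for $1\le i\le M$, then
$$|a_{j,i}|\le C\varepsilon^{1/M}\ \text{ for all } i,j,\qquad
|c_i|\le C\varepsilon^{1+1/M}\ \text{ for } i>M.$$
\end{lem}

{\em Proof.}
Put $\rho=\max_{i,j}|a_{j,i}|^{1/i}$ and $\sigma=\max_{i\le M}|c_i|^{1/i}$. On the
compact set $\rho=1$ the continuous function $\sigma$ is positive, by Theorem
\ref{rigid}, and the finitely many $c_i$ are bounded. By (\ref{scale}) we
therefore have $\rho\le K\sigma$ and $|c_i|\le K\rho^i$ everywhere, for some
constant $K$. Since $\sigma\le\varepsilon^{1/M}$, the lemma follows.\hfill$\Box$

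\section{Proof of Theorem \ref{count}}

Substitute $a_{j,i}=u_{j,i}^i$. By (\ref{scale}), $c_i$ becomes a homogeneous
polynomial of degree $i$ in the $M$ variables $u_{j,i}$. By Theorem \ref{rigid},
the only common zero of $c_1,\dots,c_M$ is the origin. The system $c_i=\gamma_i$
thus has no solutions at infinity, and B\'ezout's theorem gives $M!$ solutions
$u$. The substitution is a finite map of degree $m_1!\cdots m_k!$, so the first
assertion follows.

For the second we use the contraction of quadratic differentials, a method due to
Thurston and adapted to multiple fixed points by Epstein \cite{Ep}. Consider a
point where $c_1=\dots=c_{M-1}=0\ne c_M$. By (\ref{nu}), $\deg p_j=m_j+1$ for all
$j$. Suppose that $\sum_{i=1}^M\lambda_i\,dc_i=0$ at this point, with $\lambda_i$
not all zero. Differentiating (\ref{scale}) at $t=1$ gives $M\lambda_Mc_M=0$, so
$\lambda_M=0$. Let $\cal Q$ be the linear span of $z^{-3},z^{-4},\dots$, and put
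$$Q(z)=\sum_{i=1}^{M-1}\lambda_iz^{-i-2}\in{\cal Q}.$$
Then $Q$ has a pole of order at most $M+1$ at $0$, and $Q\not\equiv0$.

Write $F_j=p_j\circ\dots\circ p_1$ and $F_0(z)=z$. A variation of $p_j$ in the
direction $\phi(z)=z^i$, where $2\le i\le m_j+1$, produces the variation
$\dot F=(\phi\circ F_{j-1})F'/F_j'$ of $F$. Our relation says that
$\Res_0Q\dot F=0$. Since $F'(z)=1+O(z^M)$, this means that
\begin{equation}\label{res}
\Res_0\frac{Q\cdot(\phi\circ F_{j-1})}{F_j'}=0 .
\end{equation}
Define rational functions $Q_j$ by $Q_0=Q$ and
$$Q_j(w)=\sum_{p_j(z)=w}\frac{Q_{j-1}(z)}{p_j'(z)^2}.$$

\begin{lem}\label{push}
For $0\le j\le k$ we have $Q_j\in{\cal Q}$, and $(Q_j\circ F_j)(F_j')^2-Q$ is
holomorphic at $0$.
\end{lem}

{\em Proof.}
This is clear for $j=0$. Assume it for $j-1$ and put $H=Q_{j-1}/p_j'$. Changing
the variable in (\ref{res}) gives $\Res_0z^iH(z)=0$ for $2\le i\le m_j+1$. These
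functions are $O(z^{-2})$ at infinity, so the sum of their residues at the zeros
of $p_j'$ also vanishes.

The sum of the principal parts of $z^2H(z)$ at these zeros has the form $S/p_j'$,
where $\deg S<m_j$. The vanishing just found says that $S/p_j'=O(z^{-m_j-1})$ at
infinity. Hence $S=0$, and $H$ is holomorphic in $\C\setminus\{0\}$.

For $z_0\ne0$ and $w$ near $p_j(z_0)$, the preimages of $w$ near $z_0$ contribute
$$\frac1{2\pi i}\int_{|z-z_0|=\delta}\frac{H(z)\,dz}{p_j(z)-w}$$
to $Q_j(w)$, where $\delta$ is small. This is holomorphic in $w$. Thus $Q_j$ has
no finite pole other than $0$, and $(Q_j\circ p_j)(p_j')^2-Q_{j-1}$ is holomorphic
at $0$. As $w\to\infty$, each term of $Q_j(w)$ is
$O(|z|^{-2m_j-3})=o(|w|^{-2})$. So $Q_j\in{\cal Q}$, and the induction is
complete.\hfill$\Box$

\medskip
By Lemma \ref{push}, the pole of $Q_k$ has order at most $M+1$. Since
$F(z)=z+O(z^{M+1})$, it follows that $(Q_k\circ F)(F')^2-Q_k=O(1/z)$ at $0$. Hence
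$Q_k-Q$ is an element of $\cal Q$ with at most a simple pole, so $Q_k=Q$. By the
chain rule,
\begin{equation}\label{inv}
Q(w)=\sum_{F(z)=w}\frac{Q(z)}{F'(z)^2}.
\end{equation}

There is a constant $K$ such that, for small $r$, the inequality $|F(z)|>r$
implies $|z|>r-Kr^{M+1}$. The integral of $|Q|$ over the annulus
$r-Kr^{M+1}<|z|<r$ is $O(r)$, and $|Q|$ is integrable near infinity. Therefore,
with $dA$ denoting area,
$$\int_{|w|>r}\Bigg(\sum_{F(z)=w}\frac{|Q(z)|}{|F'(z)|^2}-|Q(w)|\Bigg)dA
=\int_{|F|>r}|Q|\,dA-\int_{|z|>r}|Q|\,dA\le O(r).$$
The integrand on the left is non-negative by (\ref{inv}). Letting $r\to0$ we see
that it vanishes almost everywhere. So the rational function
$$\Theta(z)=\frac{Q(z)}{Q(F(z))F'(z)^2}$$
is real almost everywhere, and hence constant. Since $\Theta(0)=1$, equation
(\ref{inv}) gives $\deg F=1$. This contradicts $c_M\ne0$. Thus
$dc_1,\dots,dc_M$ are independent and the solution is simple.\hfill$\Box$

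\section{Proof of Theorems \ref{closure} and \ref{components}}

Convergence of polynomial maps will mean convergence of the coefficients, with
bounded degrees. Composition is continuous. If $f_t\in\G$ converge to a map $f$
with non-zero Jacobian, then $f\in\G$ and $f_t^{-1}\to f^{-1}$. Indeed, the
$f_t^{-1}$ have bounded degrees, and their Taylor coefficients at $f_t(0)$
converge.

The sets $\overline{\G_d}$ are invariant under composition with affine
automorphisms on either side. If $d$ is the concatenation of $d'$ and $d''$, then
\begin{equation}\label{prod}
\G_d\subset\G_{d''}\circ\G_{d'}\qquad\text{and}\qquad
\overline{\G_{d''}}\circ\overline{\G_{d'}}\subset\overline{\G_d}.
\end{equation}
The first inclusion is clear from (\ref{jung}). For the second, note that if
$f'\in\G_{d'}$ and $f''\in\G_{d''}$, then $f''\circ\alpha\circ f'\in\G_d$ for a
generic affine $\alpha$, which may be taken close to the identity.

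The passage between compositions and automorphisms used below follows the idea of
Theorem B, but we give complete proofs.

\medskip
{\em Proof of Theorem \ref{closure}\,{\rm(i)}.}
It suffices to treat one step in the definition of $\preceq$. By (\ref{prod}) we
may ignore the entries which this step leaves unchanged. Adding $\varepsilon x^a$
to the second component of a triangular map shows that $\overline{\G_{(a)}}$
contains all maps of length at most $1$ and degree at most $a$. This settles steps
of the first kind.

Now let $d=(m+1,n+1)$ and $M=m+n$. Up to affine maps on both sides, an element of
$\G_{(M+1)}$ has the form
$$(x,y+\gamma(x)),\qquad \gamma(x)=\sum_{i=1}^M\gamma_ix^{i+1}.$$
For small $\varepsilon>0$, Theorem \ref{count} provides $p_1,p_2$ as in
(\ref{comp}), with $m_1=m$ and $m_2=n$, such that $c_i=\varepsilon\gamma_i$ for
$i\le M$. By Lemma \ref{estimate}, $p_1$ and $p_2$ tend to the identity as
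$\varepsilon\to0$, and $(p_2(p_1(x))-x)/\varepsilon\to\gamma(x)$. Put
$$P=p_1(x)+\varepsilon y,\qquad Q=\frac{p_2(P)-x}{\varepsilon}.$$
The map $(P,Q)$ is the composition of $(x,p_1(x)+\varepsilon y)$, the map $(y,x)$,
and $(x,(p_2(x)-y)/\varepsilon)$. So it lies in $\overline{\G_d}$ by (\ref{prod}).
As $\varepsilon\to0$ we have $P\to x$ and
$$Q=\frac{p_2(p_1(x)+\varepsilon y)-p_2(p_1(x))}{\varepsilon}
+\frac{p_2(p_1(x))-x}{\varepsilon}\to y+\gamma(x).$$
Thus $\G_{(M+1)}\subset\overline{\G_d}$.\hfill$\Box$

\medskip
For the converse we cut a degeneration into blocks. The next lemma contains
Furter's theorem \cite{F02} that the length cannot increase in a limit, and its
part (a) is related to his results in \cite{F09}. Only part (b) depends on
dynamics.

\begin{lem}\label{blocks}
Let $d$ be non-empty and $f\in\overline{\G_d}$. Then $d$ is a concatenation of
non-empty blocks $d^1,\dots,d^s$, and $f=h_s\circ\dots\circ h_1$, where each
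$h_r\in\G$ has length at most $1$ and

{\rm(a)} $\deg h_r\le|d^r|$, with strict inequality if $\ell(d^r)\ge2$;

{\rm(b)} $\deg h_r\le a+b-1$ if $d^r=(a,b)$.
\end{lem}

{\em Proof.}
Let $l=\ell(d)$ and choose $f_t\in\G_d$ with $f_t\to f$ as $t\to\infty$. After
inserting translations we may assume that $f$, the $f_t$, and all factors in a
decomposition (\ref{jung}) of $f_t$ fix the origin.

Let $V_{0,t}$ be the space of linear forms. For $1\le i\le l$ let $V_{i,t}$ be the
plane spanned by the two components of
$\tau_i\circ\alpha_{i-1}\circ\dots\circ\alpha_0$, and let $u_{i,t}$ be a non-zero
multiple of the first component. Then $u_{i,t}\in V_{i-1,t}\cap V_{i,t}$. For
$0<i<l$ the pair $u_{i,t},u_{i+1,t}$ is a basis of $V_{i,t}$, because $\alpha_i$
is not triangular. Choose $u_{0,t}$ and $u_{l+1,t}$ so that this also holds for
$i=0$ and $i=l$. Then, for $1\le i\le l$,
\begin{equation}\label{chain}
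u_{i+1,t}=B_{i,t}(u_{i,t})+\beta_{i,t}u_{i-1,t},\qquad
\deg B_{i,t}=d_i,\quad B_{i,t}(0)=0,\quad\beta_{i,t}\ne0,
\end{equation}
and so $\deg u_{i+1,t}=d_1\cdots d_i$.

All these polynomials lie in a fixed finite-dimensional space. Passing to a
subsequence, we may assume that the planes $V_{i,t}$ and the lines $\C u_{i,t}$,
$1\le i\le l$, converge to planes $V_i$ and lines $\Lambda_i$. We have
$\Lambda_i\subset V_{i-1}\cap V_i$. Choose bases $g_{i,t}$ of $V_{i,t}$ converging
to bases $g_i$ of $V_i$, with $g_{0,t}$ the identity and $g_{l,t}=f_t$.

Each $g_{i,t}$ is an automorphism, so $g_i$ has constant Jacobian. Call $i$
\emph{regular} if this constant is not zero; then $g_i\in\G$. The indices $0$ and
$l$ are regular. If $i<i'$ are consecutive regular indices, then
$g_{i',t}\circ g_{i,t}^{-1}$ has polydegree $(d_{i+1},\dots,d_{i'})$ and converges
to $g_{i'}\circ g_i^{-1}$. These are our blocks and factors. Composing with
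$g_{i,t}^{-1}$ does not affect regularity, so it remains to treat the case that
$0$ and $l$ are the only regular indices.

We compose $f_t$ on both sides with linear maps which converge to invertible
ones, and so arrange that
$$u_{0,t}=y,\qquad u_{1,t}=x,\qquad f_t=(u_{l,t},u_{l+1,t})=:(P_t,Q_t).$$
If $0<i<l$ and $V_i$ contains a non-constant $u\in\C[x]$, then
$u'(x)\,\partial v/\partial y=0$ for all $v\in V_i$, since $i$ is not regular.
Hence $V_i\subset\C[x]$. Starting from $\Lambda_1=\C x$, we find inductively that
$\Lambda_l\subset\C[x]$. But $\Lambda_l$ is spanned by the first component of $f$,
which has no critical points. So $\Lambda_l=\C x$, and after scaling we have
$$f=(x,cy+q(x)).$$
In particular $f$ has length at most $1$, and clearly $\deg f\le|d|$.

To complete (a), suppose that $l\ge2$ and $\deg q=|d|$. Put $N=d_l$ and
$K=|d|/N\ge2$. For large $t$ the polynomial $Q_t(x,0)$ has degree $NK$. By
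(\ref{chain}) it differs from $B_{l,t}(P_t(x,0))$ by a polynomial of degree less
than $K$, so $P_t(x,0)$ has degree exactly $K$. Completing the $N$-th power in
$B_{l,t}$, we obtain a monic polynomial $W_t(x)=\lambda_tP_t(x,0)+\mu_t$ such that
the monic multiple of $Q_t(x,0)$ differs from $W_t^N$ by terms of degree less than
$NK-K$.

The coefficients of $W_t$ are then fixed polynomials in those of this monic
multiple, so they are bounded. But $P_t\to x$ and $K\ge2$. Hence
$\lambda_t\to\infty$, and the coefficient of $x$ in $W_t$ is unbounded. This
contradiction proves (a).

To prove (b), let $d=(m+1,n+1)$ and $M=m+n$. By (\ref{chain}) we can write
$$P_t=A_t(x)+\varepsilon_ty,\qquad x=B_t(P_t)+\eta_tQ_t,$$
where $\deg A_t=m+1$, $\deg B_t=n+1$, $A_t(0)=B_t(0)=0$ and $\eta_t\ne0$. The
first components of $f_t$ and $f_t^{-1}$ are $A_t(x)+\varepsilon_ty$ and
$B_t(x)+\eta_ty$, and both tend to $x$. So $A_t$ and $B_t$ tend to the identity,
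and $\eta_t\to0$. Setting $y=0$ gives
$$B_t(A_t(x))=x-\eta_tQ_t(x,0).$$
Put $a=A_t'(0)$, $b=B_t'(0)$, $p_1(x)=A_t(x)/a$ and $p_2(x)=B_t(ax)/(ab)$. For
$i\ge1$ the coefficient $c_i$ of $p_2\circ p_1$ is $-\eta_t/(ab)$ times the
coefficient of $x^{i+1}$ in $Q_t(x,0)$. Since $ab\to1$, all $c_i$ are
$O(|\eta_t|)$. Lemma \ref{estimate} now shows that $c_i=o(|\eta_t|)$ for $i>M$.
Hence $\deg q\le M+1$, which is (b).\hfill$\Box$

\begin{lem}\label{cancel}
Let $h_1,\dots,h_s\in\G$ have length at most $1$, and let $e$ be the polydegree of
$h_s\circ\dots\circ h_1$. Then there are indices $r_1<\dots<r_{\ell(e)}$ with
$e_i\le\deg h_{r_i}$.
\end{lem}

{\em Proof.}
We use induction on $s$, the case $s=1$ being clear. Let $s\ge2$ and insert a
decomposition (\ref{jung}) of each $h_r$. If no $h_r$ is affine and none of the
affine maps at the junctions is triangular, then $e=(\deg h_1,\dots,\deg h_s)$.
Otherwise some $h_{r+1}\circ h_r$ has length at most $1$ and degree at most
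$\max\{\deg h_r,\deg h_{r+1}\}$. We treat it as one factor and apply the induction
hypothesis.\hfill$\Box$

\medskip
{\em Proof of Theorem \ref{closure}\,{\rm(ii)}.}
We may assume that $d$ is non-empty. Apply Lemmas \ref{blocks} and \ref{cancel} to
some $f\in\G_e\cap\overline{\G_d}$. Since $s\ge\ell(e)\ge\ell(d)-1$, all blocks
have length $1$, except possibly for one block $(a,b)$. Let $d'\preceq d$ be
obtained by replacing this block, if present, by $a+b-1$. Then $\deg h_r\le d'_r$
for all $r$. By Lemma \ref{cancel}, $e$ arises from $d'$ by lowering and deleting
entries. So $e\preceq d'\preceq d$.\hfill$\Box$

\medskip
Corollary \ref{two} follows at once, since every non-empty $e$ satisfies the
length condition when $\ell(d)=2$.

\medskip
{\em Proof of Theorem \ref{components}.}
Let $e$ be non-empty and $e^*=\max_ie_i$. We claim that if $\G_e$ meets
$\overline{\G_d}$ and $e\ne d$, then
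\begin{equation}\label{drop}
|d|\ge|e|\left(1+1/e^*\right).
\end{equation}
Apply Lemmas \ref{blocks} and \ref{cancel}. If $\ell(e)<s$, then $|d|\ge2|e|$. If
$\ell(e)=s$, then $e_r\le|d^r|$ for all $r$. By Lemma \ref{blocks}(a), equality
for all $r$ would force $e=d$. So $|d^r|\ge e_r+1$ for some $r$, and (\ref{drop})
follows.

The variety $\G_{\le n}$ is the union of the finitely many irreducible closed sets
$\overline{\G_e}$ with $e$ non-empty and $|e|\le n$. These sets are distinct by
(\ref{drop}), and the components are the maximal ones. If $n<|e|(1+1/e^*)$, then
$\overline{\G_e}$ is maximal by (\ref{drop}). Otherwise we raise a largest entry
of $e$ by $1$, and obtain $d$ with $|d|\le n$ and
$\overline{\G_e}\subset\overline{\G_d}$.\hfill$\Box$

\section{Proof of Theorem \ref{laurent}}

Replacing $z$ by $1/z$ and multiplying by a constant, we may assume that $m\le2$
and $b_{-m}=1$. Let $\kappa_s$ be the constant term of $L^s$. If $m=1$ and $j$ is
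the least non-negative index with $b_j\ne0$, then $\kappa_{j+1}=(j+1)b_j\ne0$, as
required. So let $m=2$.

The polynomial $P(z)=z^2L(z)$ has degree $n+2$, and $P(0)=1$. For small $t$ we
have
$$z^2-tP(z)=(z-z_1)(z-z_2)B(z),$$
where $z_1,z_2$ are close to $0$ and $B$ is close to $1$ on the closed unit disc.
Thus $1-tL(z)=(1-z_1/z)(1-z_2/z)B(z)$. Taking logarithms and averaging over
$|z|=1$ gives $\log B(0)=-\sum_{s\ge1}\kappa_st^s/s$. Since $z_1z_2B(0)=-t$, we
obtain
$$z_1z_2=-tE(t),\qquad E(t)=\exp\sum_{s\ge1}\frac{\kappa_st^s}{s}.$$

The function $1/L=z^2+O(z^3)$ is invariant under a holomorphic involution
$\sigma(z)=-z+O(z^2)$ defined near $0$. For $t=1/L(z)$ the two roots above are $z$
and $\sigma(z)$. Hence
$$\sigma(z)=R(z)\,E\!\left(\frac1{L(z)}\right),\qquad R(z)=-\frac{z}{P(z)}.$$
The rational function $R$ is our auxiliary map. It has degree $n+2$, so it is not
an involution, and therefore not all $\kappa_s$ vanish. Let $\nu$ be the first
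index with $\kappa_\nu\ne0$, and put $\kappa=\kappa_\nu/\nu$. Then
$R(z)=\sigma(z)+\kappa z^{2\nu+1}+O(z^{2\nu+2})$, so that
$$R(R(z))=z-2\kappa z^{2\nu+1}+O(z^{2\nu+2}).$$

Apply Lemma \ref{fatou} to $R\circ R$. Its $2\nu$ directions form $\nu$ pairs
$\pm v$. The domain $U_v$ contains a critical point $\zeta$ of $R\circ R$, and one
of $\zeta$, $R(\zeta)$ is a critical point of $R$. Since $R'(0)=-1$, the $R$-orbit
of this critical point tends to $0$, without reaching it, alternately in the
directions $v$ and $-v$.

Different pairs therefore give different critical points of $R$. None of them is
$\infty$, because $R(\infty)=0$. The finite critical points of $R$, including any
multiple poles, are zeros of the polynomial $P(z)-zP'(z)$ of degree $n+2$. Hence
$\nu\le n+2$.\hfill$\Box$

\section{Examples}

\noindent
1. For $p_1(z)=z+az^2$ and $p_2(z)=z-az^2$ we have $F(z)=z-2a^2z^3-a^3z^4$. So
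$c_1=0$, $c_2=1$ has two solutions, in agreement with Theorem \ref{count}. With
$\varepsilon=-2a^2\to0$, the construction in \S4 gives maps in $\G_{(2,2)}$ which
converge to $(x,y+x^3)$.

\medskip\noindent
2. For $p(z)=z+z^{m+1}$ we have $g_i=0$ unless $m$ divides $i$. So $m$ cannot be
replaced by $m-1$ in Corollary \ref{gap}.

\medskip\noindent
3. Theorem \ref{rigid} holds over every field of characteristic $0$, since the
field generated by the coefficients embeds in $\C$. It fails in characteristic
$\pi>0$. There the composition of $z+z^\pi$ and $z-z^\pi$ is $z-z^{\pi^2}$, and
$\pi^2-1>2\pi-2=M$.

\medskip\noindent
4. Edo and Furter \cite{EF} showed that $\G_{(19)}$ meets
$\overline{\G_{(11,3,3)}}$. Since $(c)\preceq(11,3,3)$ only for $c\le15$, the
length condition in Theorem \ref{closure}(ii) is best possible.

\medskip\noindent
5. By Theorem \ref{components}, $\G_{\le28}$ has $22$ irreducible components. They
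correspond to the rearrangements of
$$(28),\ (2,14),\ (3,9),\ (4,7),\ (5,5),\ (2,2,7),\ (2,3,4),\ (3,3,3),\ (2,2,2,3).$$

\noindent
6. If $n$ is odd and $L(z)=z^{-2}+z^n$, then $L^\nu$ has a non-zero constant term
only when $n+2$ divides $\nu$. So the bound in Theorem \ref{laurent} is attained.

\medskip
When $c_1=\dots=c_{M-1}=0$ and $c_M=1$, each of the $M$ Leau domains of $F$
contains exactly one critical value, and $m_j$ of these come from $p_j$. The
number of such labellings of the domains equals the number of solutions in Theorem
\ref{count}. It seems likely that every labelling occurs exactly once, but we have
not proved this.

\end{document}
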